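\documentclass[10pt,leqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Bis}{\operatorname{Bis}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\numberwithin{equation}{section}

\begin{document}

\title[A Sharp Frankel Theorem for the Calabi Operator]{A Sharp Frankel Theorem for the Calabi Curvature Operator}
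\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed K\"ahler manifold of dimension $n$ with $\frac n2$-positive Calabi curvature operator is biholomorphic to $\CP^n$. This answers a question of Broder, Nienhaus, Petersen, Stanfield and Wink, and the constant is optimal in every dimension. We also classify the $\frac n2$-nonnegative case, where the only further locally irreducible example is the quadric with its symmetric metric. A Tachibana theorem for the Calabi operator follows. The proof combines a Bochner formula for twisted forms with the geometry of rational curves.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to determine how much partial positivity of the Calabi curvature operator forces a closed K\"ahler manifold to be complex projective space. This operator is the self-adjoint endomorphism $C$ of the bundle $S^{2,0}$ of symmetric tensors in $T^{1,0}\otimes T^{1,0}$ with Hermitian form
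\[
\langle CS,S\rangle=R_{\alpha\bar\beta\gamma\bar\delta}\,S^{\alpha\gamma}\,\overline{S^{\beta\delta}}.
\]
It goes back to Calabi and Vesentini \cite{CV}. If $C>0$, then the bisectional curvature is positive, and the manifold is $\CP^n$ by the solution of the Frankel conjecture due to Mori \cite{Mori} and Siu and Yau \cite{SY}. Extending work of Ogiue and Tachibana \cite{OT}, Broder, Nienhaus, Petersen, Stanfield and Wink \cite{BNPSW} showed that $\frac n2$-positivity of $C$ already yields the rational cohomology of $\CP^n$; see also \cite{WY}. They asked whether it yields a biholomorphism. We show that it does.

\begin{maintheorem}\label{thm:positive}
A closed K\"ahler manifold of complex dimension $n\geq2$ with $\frac n2$-positive Calabi curvature operator is biholomorphic to $\CP^n$.
\end{maintheorem}

If $\sigma_1\leq\sigma_2\leq\cdots$ are the eigenvalues of $C$ and $k\geq1$ is real, then \emph{$k$-positive} means that
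\[
\sigma_1+\dots+\sigma_{\lfloor k\rfloor}+(k-\lfloor k\rfloor)\,\sigma_{\lfloor k\rfloor+1}>0
\]
at every point, and \emph{$k$-nonnegative} refers to the weak inequality. For $n\geq3$ the hypothesis of Theorem \ref{thm:positive} allows negative holomorphic sectional and negative orthogonal bisectional curvatures. The quadric $Q^n$ with its symmetric metric is $k$-positive for every $k>\frac n2$, so the constant cannot be raised. The borderline case is described by the following counterpart of Mok's uniformization theorem \cite{Mok}.

\begin{maintheorem}\label{thm:nonnegative}
Let $(M,g)$ be a closed K\"ahler manifold of complex dimension $n\geq2$ with $\frac n2$-nonnegative Calabi curvature operator. Then one of the following holds.
\begin{enumerate}
\item[(a)] $M$ is biholomorphic to $\CP^n$.
\item[(b)] Up to scaling, $(M,g)$ is holomorphically isometric to the symmetric quadric $Q^n$.
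\item[(c)] $C\geq0$, and the universal cover is holomorphically isometric to a product $\CC^k\times(\CP^{n_1},g_1)\times\dots\times(\CP^{n_r},g_r)$, where $k,r\geq0$, the factor $\CC^k$ is flat, and the $g_i$ are K\"ahler metrics.
\end{enumerate}
\end{maintheorem}

In the classification \cite[Theorem B]{BNPSW}, the place of (a) is taken by an unspecified rational cohomology $\CP^n$. That class contains the odd-dimensional quadrics and other Fano manifolds.

Rigidity of K\"ahler-Einstein metrics in terms of $C$ was studied by El-Hasan, Li, Nienhaus, Petersen, Stanfield and Wink \cite{ELNPSW}. For $\Ric=\lambda g$ with $\lambda\geq0$, they assume that the shifted operator $C-\frac{\lambda}{n+1}\id$ is $\frac{2(n+1)}5$-nonnegative, and they raise the problem of working with $C$ itself. Dai, Fu and Lu \cite{DFL} require a partial sum of the eigenvalues to be at least a positive multiple of the scalar curvature. Theorem \ref{thm:nonnegative} gives a Tachibana theorem with no such shift.

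\begin{maintheorem}\label{thm:tachibana}
A closed K\"ahler manifold of complex dimension $n\geq 2$ with constant scalar curvature and $\frac n2$-nonnegative Calabi curvature operator is locally symmetric. If it is Einstein, then it is flat, a symmetric quadric, or a product of projective spaces with Fubini-Study metrics. If $C$ is $\frac n2$-positive, then it is $\CP^n$ with a Fubini-Study metric.
\end{maintheorem}

For $n\geq4$ we have $\frac{2(n+1)}5\leq\frac n2$, so this contains the rigidity theorem of \cite{ELNPSW}. We do not use the Bochner formula for the curvature tensor, and we do not decide the pointwise questions on its sign posed there.

The analytic input is instead a formula for forms with values in a line bundle. A tensor $S\in S^{2,0}$ gives an operator $P_S$ from $(p,q)$-forms to $(p+1,q-1)$-forms, see Definition \ref{def:action}. We write $P_A=P_{S_A}$, where $\{S_A\}$ is a unitary eigenbasis with $CS_A=\sigma_AS_A$, and we split $\nabla=\nabla'+\nabla''$ into types.

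\begin{maintheorem}\label{thm:bochner}
Let $(M^n,\omega)$ be a closed K\"ahler manifold and $L$ a Hermitian holomorphic line bundle with curvature $\sqrt{-1}\,\Theta=t\omega$, $t\in\R$. Let $\varphi$ be a primitive $\bar\partial$-harmonic $(p,q)$-form with values in $L$, and set $\kappa=\frac{p(n+1-q)}{p+1}$. Then
\[
\int_M\sum_A\sigma_A\bigl(\kappa|P_A\varphi|^2+q|P_A^*\varphi|^2\bigr)
=-\kappa\|\nabla''\varphi\|^2-q\Bigl(\|\nabla'\varphi\|^2-\frac{\|\partial\varphi\|^2}{p+1}\Bigr)\leq0 .
\]
\end{maintheorem}

Wang and Yang \cite{WY} obtained a Weitzenb\"ock formula for bundle-valued forms in terms of $C$, with vanishing theorems whose hypotheses depend on the bidegree. The point of Theorem \ref{thm:bochner} is that $t$ has been eliminated, and that the resulting weights are controlled by $\frac n2$-positivity in all bidegrees at once. This gives Bott vanishing: $H^q(M,\Omega^p\otimes L)=0$ for all ample $L$ and $q\geq1$.

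In Section \ref{sec:curves} we use the curvature assumption a second time, on rational curves and on the cones they sweep out, to show that the Fano index is at least $\frac n2+1$. In Section \ref{sec:proof} we compute one Chern number in two ways and find that only $\CP^n$ has all of these properties.

The examples in Section \ref{sec:examples} suggest that Theorem \ref{thm:positive} is the case $r=1$ of a more general statement.

\begin{question}
Let $M^n$ be a Fano manifold with $b_2=1$ and $r\leq n$ a positive integer. If $M$ has a K\"ahler metric with $\frac{rn}2$-positive Calabi curvature operator, is its index at least $n+2-r$?
\end{question}

\section{Preliminaries}

\subsection{Conventions}
Manifolds are connected. We write $T=T^{1,0}M$ and use a local unitary frame $Z_\alpha$ with dual frame $\theta^\alpha$, so that $\omega=\sqrt{-1}\,\theta^\alpha\wedge\bar\theta^\alpha$. Repeated Greek indices are summed unless stated otherwise. Inner products are Hermitian, $|S|^2=\sum|S^{\alpha\gamma}|^2$, and the monomials $\theta^I\wedge\bar\theta^J$ are orthonormal. The $L^2$-norm is $\|\cdot\|$. Curvature is normalized so that $C=2\id$ for the Fubini-Study metric with $R_{\alpha\bar\beta\gamma\bar\delta}=g_{\alpha\bar\beta}g_{\gamma\bar\delta}+g_{\alpha\bar\delta}g_{\gamma\bar\beta}$. In terms of the eigenbasis,
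\begin{equation}\label{eq:spectral}
\sum_A\sigma_A\overline{S_A^{\alpha\gamma}}S_A^{\beta\delta}=R_{\alpha\bar\beta\gamma\bar\delta},
\qquad
\sum_A\overline{S_A^{\alpha\gamma}}S_A^{\beta\delta}=\tfrac12\bigl(g_{\alpha\bar\beta}g_{\gamma\bar\delta}+g_{\alpha\bar\delta}g_{\gamma\bar\beta}\bigr).
\end{equation}
Throughout, $U$ denotes the open set
\[
U=\{x\in M:\sigma_1(x)<0\}.
\]
If $C$ is $\frac n2$-nonnegative and $U\neq\emptyset$, then $n\geq3$.

\subsection{The Weight Principle}
We need the weight principle of \cite{NPW} together with its equality case.

\begin{lemma}\label{lem:weight}
Let $C$ be $\frac n2$-nonnegative. Suppose that $W>0$, $0\leq w_A\leq W$ and $\sum w_A\geq\frac n2W$. Then $\sum\sigma_Aw_A\geq0$. If equality holds at a point of $U$, then $\sum w_A=\frac n2W$ and $w_1=W$.
\end{lemma}

\begin{proof}
Put $m=\lfloor\frac n2\rfloor$ and $\sigma=\sigma_{m+1}$. Then $\sigma\geq0$, with $\sigma>0$ on $U$, and
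\begin{align*}
\sum_A\sigma_Aw_A={}&W\Bigl(\sum_{A\leq m}\sigma_A+\bigl(\tfrac n2-m\bigr)\sigma\Bigr)+\sigma\Bigl(\sum_Aw_A-\tfrac n2W\Bigr)\\
&+\sum_{A\leq m}(\sigma-\sigma_A)(W-w_A)+\sum_{A>m}(\sigma_A-\sigma)w_A .
\end{align*}
Every term on the right is nonnegative.
\end{proof}

For orthogonal subspaces $V_1,V_2\subset T_x$ with unitary bases $X_i$ and $Y_j$, set
\[
\Bis(V_1,V_2)=\sum_{i,j}R(X_i,\bar X_i,Y_j,\bar Y_j).
\]

\begin{lemma}\label{lem:curvature}
Let $C$ be $\frac n2$-nonnegative.
\begin{enumerate}
\item[(a)] $\Ric\geq0$ on $M$ and $\Ric>0$ on $U$.
\item[(b)] If $\dim V_1\cdot\dim V_2\geq\frac n2$, then $\Bis(V_1,V_2)\geq0$. If $\dim V_1\cdot\dim V_2>\frac n2$ and $x\in U$, then $\Bis(V_1,V_2)>0$.
\item[(c)] On no nonempty open subset of $U$ does $T$ have a nontrivial parallel orthogonal splitting.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:spectral}, $\Ric(Z_1,\bar Z_1)=\sum\sigma_Aw_A$ with $w_A=\sum_\gamma|S_A^{1\gamma}|^2\leq1$ and $\sum w_A=\frac{n+1}2$. If $\Pi$ is the orthogonal projection onto $V_1\odot V_2$, then $2\Bis(V_1,V_2)=\tr(\Pi C)=\sum\sigma_A|\Pi S_A|^2$. These weights are at most $1$ and add up to $\dim V_1\cdot\dim V_2$. So (a) and (b) follow from Lemma \ref{lem:weight}. A parallel splitting $T=V_1\oplus V_2$ has $\Bis(V_1,V_2)=0$ and $\dim V_1\cdot\dim V_2\geq n-1>\frac n2$, contrary to (b).
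\end{proof}

\subsection{The Action on Forms}
Let $\eps_\alpha$ and $\bar\eps_\alpha$ be exterior multiplication by $\theta^\alpha$ and $\bar\theta^\alpha$, and let $\iota_\alpha$ and $\bar\iota_\alpha$ be their adjoints. Put $\Lambda=\bar\iota_\alpha\iota_\alpha$. A form $\varphi$ is primitive exactly when $\Lambda\varphi=0$, and nonzero primitive $(p,q)$-forms have $p+q\leq n$.

\begin{definition}\label{def:action}
For $S\in S^{2,0}$ let $P_S=\overline{S^{\alpha\gamma}}\,\eps_\gamma\bar\iota_\alpha$. Its adjoint is $P_S^*=S^{\beta\delta}\,\bar\eps_\beta\iota_\delta$.
\end{definition}

Up to conventions this is the action used in \cite{BNPSW,WY}. Complex conjugation interchanges $P_S$ and $P_S^*$. Part (b) of the next lemma is a form of C.~N.~Yang's bound for fermion pairs \cite{Yang}; compare also \cite{WY}.

\begin{lemma}\label{lem:action}
Let $\varphi$ be a $(p,q)$-form with $q\geq1$, and let $|S|=1$.
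\begin{enumerate}
\item[(a)] If $\varphi$ is primitive, then
\[
\sum_A|P_A\varphi|^2=\frac{q(n+1-p)}2|\varphi|^2,\qquad
\sum_A|P_A^*\varphi|^2=\frac{p(n+1-q)}2|\varphi|^2 .
\]
\item[(b)] We have
\[
|P_S\varphi|^2\leq\frac{q(p+1)}{p+q}|\varphi|^2,\qquad
|P_S^*\varphi|^2\leq\frac{p(q+1)}{p+q}|\varphi|^2 .
\]
\item[(c)] Suppose that $q=1$, $p\geq1$, $\varphi\neq0$, and that both inequalities in \textup{(b)} are equalities. View $\varphi$ as a $T$-valued $(p,0)$-form via $\bar\theta^\alpha\mapsto Z_\alpha$. Then the image $V$ of $\varphi\colon\bigwedge^pT\to T$ has dimension $p+1$, and $\{v\in T:\varphi(v,\cdot,\dots,\cdot)=0\}=V^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:spectral}, on $(p,q)$-forms
\[
2\sum_AP_A^*P_A=\bar\eps_\alpha\iota_\gamma\eps_\gamma\bar\iota_\alpha+\bar\eps_\gamma\iota_\alpha\eps_\gamma\bar\iota_\alpha=q(n-p)+q-\Lambda^*\Lambda .
\]
This gives the first identity. The second follows by conjugation.

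(b) We suspend the summation convention for the rest of the proof. Choose the frame so that $S=\sum\rho_\alpha Z_\alpha\otimes Z_\alpha$ with $\rho_\alpha\geq0$ and $\sum\rho_\alpha^2=1$. Then $P=P_S=\sum\rho_\alpha E_\alpha$, where $E_\alpha=\eps_\alpha\bar\iota_\alpha$. The operator $E_\alpha^*E_\alpha$ projects onto the monomials that contain $\bar\theta^\alpha$ but not $\theta^\alpha$, and $E_\alpha E_\alpha^*$ projects onto those that contain $\theta^\alpha$ but not $\bar\theta^\alpha$. Hence
\[
x=\sum_\alpha\rho_\alpha^2|E_\alpha\varphi|^2,\qquad y=\sum_\alpha\rho_\alpha^2|E_\alpha^*\varphi|^2
\]
satisfy $x+y\leq|\varphi|^2$. A monomial of type $(p+1,q-1)$ occurs in $E_\alpha\varphi$ for at most $p+1$ values of $\alpha$. By Cauchy-Schwarz $|P\varphi|^2\leq(p+1)x$, and likewise $|P^*\varphi|^2\leq(q+1)y$. Since $E_\alpha$ commutes with $E_\beta^*$ for $\alpha\neq\beta$, we also have $|P\varphi|^2-|P^*\varphi|^2=x-y$. Therefore $|P\varphi|^2\leq x+qy$, and
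\[
(p+q)|P\varphi|^2\leq(q-1)(p+1)x+(p+1)(x+qy)\leq q(p+1)|\varphi|^2 .
\]
The second inequality is trivial for $p=0$ and follows by conjugation for $p\geq1$.

(c) By (b) we have $P^*P\leq\id$ on $(p,1)$-forms, so the first equality means $P^*P\varphi=\varphi$. The $(p+1,0)$-form $\eta=P\varphi$ thus satisfies $\varphi=P^*\eta$, $|\eta|=|\varphi|$ and $PP^*\eta=\eta$. Now $PP^*\theta^I=(\sum_{\alpha\in I}\rho_\alpha^2)\theta^I$. So every $I$ occurring in $\eta$ contains $I_0=\{\alpha:\rho_\alpha\neq0\}$, and in particular $|I_0|\leq p+1$. The second equality gives
\[
\frac{2p}{p+1}|\eta|^2=|P^*P^*\eta|^2=4\sum_{\alpha<\beta}\rho_\alpha^2\rho_\beta^2\,|\eta|^2=2\Bigl(1-\sum_\alpha\rho_\alpha^4\Bigr)|\eta|^2 .
\]
Thus $\sum\rho_\alpha^4=\frac1{p+1}$, which forces $|I_0|=p+1$ and equal $\rho_\alpha$ on $I_0$. Consequently $\varphi$ is a nonzero multiple of $\sum_{\alpha\in I_0}(\iota_\alpha\theta^{I_0})\otimes Z_\alpha$. The claim holds with $V=\operatorname{span}\{Z_\alpha:\alpha\in I_0\}$.
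\end{proof}

\section{A Twisted Bochner Formula}

In this section $M$ is closed and $L$ has curvature $\sqrt{-1}\,\Theta=t\omega$. On $L$-valued forms, with $\partial$ the $(1,0)$-part of the Chern connection,
\[
\bar\partial=\bar\eps_\beta\nabla_{\bar\beta},\qquad
\bar\partial^*=-\bar\iota_\alpha\nabla_\alpha,\qquad
\partial=\eps_\alpha\nabla_\alpha,\qquad
\partial^*=-\iota_\beta\nabla_{\bar\beta}.
\]
The K\"ahler and Akizuki-Nakano identities on $(p,q)$-forms read
\begin{equation}\label{eq:kahler}
[\Lambda,\bar\partial]=\partial^*,\qquad
\bar\partial^*\partial^*+\partial^*\bar\partial^*=t\Lambda,\qquad
\Delta_{\bar\partial}=\Delta_\partial+t(p+q-n).
\end{equation}
The first formula below is a case of the one in \cite{WY}; for trivial $L$ see \cite{OT,BNPSW}. We derive both formulas in order to fix the constants.

\begin{proposition}\label{prop:weitzenbock}
On $L$-valued $(p,q)$-forms,
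\begin{align}
\Delta_{\bar\partial}&=(\nabla'')^*\nabla''+tq+\sum_A\sigma_AP_A^*P_A,\label{eq:W1}\\
\Delta_{\partial}&=(\nabla')^*\nabla'-tp+\sum_A\sigma_AP_AP_A^*.\label{eq:W2}
\end{align}
\end{proposition}

\begin{proof}
The anticommutation relations give
\[
\Delta_{\bar\partial}=(\nabla'')^*\nabla''+\bar\eps_\beta\bar\iota_\alpha[\nabla_\alpha,\nabla_{\bar\beta}],\qquad
\Delta_\partial=(\nabla')^*\nabla'-\eps_\alpha\iota_\beta[\nabla_\alpha,\nabla_{\bar\beta}],
\]
and the commutator of second covariant derivatives is
\[
[\nabla_\alpha,\nabla_{\bar\beta}]=t\,g_{\alpha\bar\beta}+R_{\alpha\bar\beta\gamma\bar\delta}(\bar\eps_\delta\bar\iota_\gamma-\eps_\gamma\iota_\delta).
\]
As $R_{\alpha\bar\beta\gamma\bar\delta}$ is symmetric in $\alpha,\gamma$, we have
$R_{\alpha\bar\beta\gamma\bar\delta}\,\bar\eps_\beta\bar\iota_\alpha\bar\eps_\delta\bar\iota_\gamma=R_{\alpha\bar\beta\gamma\bar\gamma}\,\bar\eps_\beta\bar\iota_\alpha$. Hence
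\begin{align*}
R_{\alpha\bar\beta\gamma\bar\delta}\,\bar\eps_\beta\bar\iota_\alpha(\bar\eps_\delta\bar\iota_\gamma-\eps_\gamma\iota_\delta)
&=R_{\alpha\bar\beta\gamma\bar\delta}\,\bar\eps_\beta\bar\iota_\alpha\iota_\delta\eps_\gamma\\
&=R_{\alpha\bar\beta\gamma\bar\delta}\,(\bar\eps_\beta\iota_\delta)(\eps_\gamma\bar\iota_\alpha)=\sum_A\sigma_AP_A^*P_A
\end{align*}
by \eqref{eq:spectral}. In the same way,
\[
R_{\alpha\bar\beta\gamma\bar\delta}\,\eps_\alpha\iota_\beta(\eps_\gamma\iota_\delta-\bar\eps_\delta\bar\iota_\gamma)
=R_{\alpha\bar\beta\gamma\bar\delta}\,(\eps_\alpha\bar\iota_\gamma)(\bar\eps_\delta\iota_\beta)=\sum_A\sigma_AP_AP_A^*.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bochner}]
From $\Lambda\varphi=0$, $\bar\partial\varphi=0$ and \eqref{eq:kahler} we get $\partial^*\varphi=0$, and then
\begin{equation}\label{eq:del}
\|\partial\varphi\|^2=(\Delta_\partial\varphi,\varphi)=t(n-p-q)\|\varphi\|^2 .
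\end{equation}
Thus $\frac p{p+1}\|\partial\varphi\|^2+tp\|\varphi\|^2=t\kappa\|\varphi\|^2$. Pairing \eqref{eq:W1} and \eqref{eq:W2} with $\varphi$ now gives
\begin{align}
\int_M\sum_A\sigma_A|P_A\varphi|^2&=-\|\nabla''\varphi\|^2-tq\|\varphi\|^2,\label{eq:first}\\
\int_M\sum_A\sigma_A|P_A^*\varphi|^2&=-\Bigl(\|\nabla'\varphi\|^2-\frac{\|\partial\varphi\|^2}{p+1}\Bigr)+t\kappa\|\varphi\|^2.\notag
\end{align}
Add $\kappa$ times the first equation to $q$ times the second. The sign follows from the pointwise Cauchy-Schwarz inequality $|\partial\varphi|^2\leq(p+1)|\nabla'\varphi|^2$.
\end{proof}

The case $U=\emptyset$ of Theorem \ref{thm:nonnegative} will follow from Mok's theorem. We therefore work under the following assumption.
\begin{enumerate}
\item[$(*)$] $(M,g)$ is a closed K\"ahler manifold, $C$ is $\frac n2$-nonnegative, $U\neq\emptyset$, and $(M,g)$ is not a rescaled symmetric quadric.
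\end{enumerate}

\begin{theorem}\label{thm:vanishing}
Assume $(*)$ and $t\geq0$. Then every primitive $\bar\partial$-harmonic $L$-valued $(p,q)$-form $\varphi$ with $q\geq1$ vanishes.
\end{theorem}

\begin{proof}
Suppose $\varphi\not\equiv0$, so that $p+q\leq n$. Note that if $\nabla''\varphi=0$, then the parallel identification $\bar\theta^\alpha\mapsto Z_\alpha$ turns $\varphi$ into a holomorphic section of $\Omega^p\otimes\bigwedge^qT\otimes L$. In that case the open set $U'=U\cap\{\varphi\neq0\}$ is nonempty.

Let first $p=0$. By Lemma \ref{lem:action}, the weights $|P_A\varphi|^2$ are at most $|\varphi|^2$ and add up to $\frac{q(n+1)}2|\varphi|^2$. By Lemma \ref{lem:weight}, the integrand in \eqref{eq:first} is nonnegative, and positive on $U'$. Hence $\nabla''\varphi=0$ and $U'=\emptyset$, a contradiction.

Now let $p\geq1$, so that $\kappa>0$, and put $w_A=\kappa|P_A\varphi|^2+q|P_A^*\varphi|^2$. Lemma \ref{lem:action} gives
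\[
w_A\leq W:=\frac{pq(n+2)}{p+q}|\varphi|^2,\qquad
\sum_Aw_A=\frac{pq(n+2)(n+1-q)}{2(p+1)}|\varphi|^2 .
\]
Where $\varphi\neq0$, the ratio is
\begin{equation}\label{eq:ratio}
\frac1W\sum_Aw_A=\frac{(n+1-q)(p+q)}{2(p+1)}=\frac n2+\frac{(q-1)(n-p-q)}{2(p+1)}\geq\frac n2 .
\end{equation}
Lemma \ref{lem:weight} and Theorem \ref{thm:bochner} imply
\[
\sum_A\sigma_Aw_A\equiv0,\qquad\nabla''\varphi=0,\qquad(p+1)\|\nabla'\varphi\|^2=\|\partial\varphi\|^2 .
\]
So $U'\neq\emptyset$. By the equality case of Lemma \ref{lem:weight}, equality holds in \eqref{eq:ratio}, and $w_1=W$ on $U'$. Two cases remain.

\emph{Case 1: $q=1$ and $p+1<n$.} Lemma \ref{lem:action}(c) applies at every point of $U'$, with $S=S_1$. It gives a nontrivial splitting $T=V\oplus V^\perp$ over $U'$. Here $V$ is the image and $V^\perp$ is the kernel of a holomorphic bundle map of constant rank, so both are holomorphic subbundles. An orthogonal holomorphic splitting is preserved by the Chern connection, which is the Levi-Civita connection. This contradicts Lemma \ref{lem:curvature}(c).

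\emph{Case 2: $p+q=n$.} By \eqref{eq:del}, $\partial\varphi=0$, so $\varphi$ is parallel. The holonomy group therefore preserves a line of primitive $(p,q)$-forms. Since $p,q\geq1$, these forms make up an irreducible $U(n)$-module of dimension greater than one. So the restricted holonomy is not $U(n)$. By Lemma \ref{lem:curvature} it is irreducible and $g$ is not Ricci-flat. The Berger-Simons theorem \cite[Chapter 10]{Besse} shows that $g$ is locally symmetric. Then $g$ is Einstein with $\Ric>0$, so $M$ is simply connected and is an irreducible Hermitian symmetric space of compact type. It is not $\CP^n$, since $U\neq\emptyset$. By Table \ref{tab:symmetric} it is the quadric, contrary to $(*)$.
\end{proof}

\begin{corollary}\label{cor:bott}
Assume $(*)$. Then the ring $H^*(M,\R)$ is generated by $[\omega]$, $M$ is Fano, and $H^q(M,\Omega^p\otimes L)=0$ for every ample line bundle $L$, all $p\geq0$ and all $q\geq1$.
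\end{corollary}

\begin{proof}
For trivial $L$, Theorem \ref{thm:vanishing} and conjugation show that there is no primitive cohomology in positive degree. The Lefschetz decomposition gives the first claim. The total scalar curvature is positive by Lemma \ref{lem:curvature}(a), so $c_1(M)$ is a positive multiple of $[\omega]$ and $M$ is Fano.

By the $\partial\bar\partial$-lemma, an ample $L$ has a metric of curvature $t\omega$ with $t>0$. If $\varphi$ is $\bar\partial$-harmonic, then \eqref{eq:kahler} gives
\[
t\Lambda\varphi=\bar\partial^*\partial^*\varphi=-\bar\partial^*\bar\partial\Lambda\varphi .
\]
Pairing with $\Lambda\varphi$ shows that $\varphi$ is primitive, and Theorem \ref{thm:vanishing} applies.
\end{proof}

\section{Rational Curves}\label{sec:curves}

Corollary \ref{cor:bott} is strongest for line bundles that are small compared with $-K_M$. The aim of this section is to produce one.

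\begin{theorem}\label{thm:index}
Assume $(*)$. Then $-K_M=dH$ for an ample divisor $H$ and an integer $d\geq\frac n2+1$.
\end{theorem}

The \emph{degree} of a rational curve $f\colon\CP^1\to M$ is $\deg f^*T$. The curve is \emph{free} if $f^*T$ is nef and \emph{very free} if $f^*T$ is ample. A \emph{family} is an irreducible component of the normalized space of rational curves. We use the following facts about Fano manifolds. For (R1)--(R3) see \cite[Chapters II, IV, V]{Kollar} and \cite[Chapters 2--5]{Debarre}, and for (R4) see \cite{CMS,Kebekus}.

\begin{enumerate}
\item[(R1)] Every component of $\Hom(\CP^1,M)$ through a map of degree $e$ has dimension at least $e+n$. At a free map the space is smooth of this dimension, and the deformations of the map dominate $M$. All curves of a given degree through a general point are free.
\item[(R2)] Every rational curve is homologous to a sum of rational curves of degree at most $n+1$. If the members of a family cannot degenerate to reducible or multiple curves, then the family is proper, and only finitely many members pass through two given distinct points.
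\item[(R3)] $M$ is simply connected, and every point lies on a very free curve.
\item[(R4)] If a proper family of degree $n+1$ covers $M$, then $M\cong\CP^n$.
\end{enumerate}

\subsection{Short Curves}
We assume $(*)$ throughout this subsection.

\begin{lemma}\label{lem:length}
Every rational curve $f$ in $M$ has degree at least $\frac n2+1$.
\end{lemma}

\begin{proof}
If $f$ misses $U$, then the bisectional curvature along $f$ is nonnegative. Hence $f$ is free, and by (R1) it can be deformed to meet $U$. So we may assume that $f$ meets $U$.

The tangent lines of $f$ span a line subbundle of $f^*T$ of degree at least $2$. Write the quotient as $\bigoplus_{i=1}^{n-1}\mathcal O(a_i)$ with $a_1\leq\dots\leq a_{n-1}$, and let $m=\lfloor\frac n2\rfloor+1\leq n-1$. Identify the quotient $\bigoplus_{i\leq m}\mathcal O(a_i)$ of $f^*T$ with the orthogonal complement $V$ of its kernel. Curvature increases in quotients, so Lemma \ref{lem:curvature}(b) gives
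\[
2\pi(a_1+\dots+a_m)\geq\int_{\CP^1}\Bis(\CC f',V)\,f^*\omega>0 .
\]
Thus $a_1+\dots+a_m\geq1$ and $a_i\geq1$ for $i\geq m$. The degree is at least $2+1+(n-1-m)\geq\frac n2+1$.
\end{proof}

Call a rational curve \emph{short} if its degree is at most $n+1$. By Lemma \ref{lem:length}, short curves are birational onto their images, and their families satisfy the hypothesis in (R2).

Let $\mathcal V$ be a family of short curves of degree $e$. Its universal $\CP^1$-bundle $\mathcal U\to\mathcal V$ has dimension at least $e+n-2$ and maps onto a subvariety $Y\subset M$, say of codimension $c$. For $y\in Y$, let $B$ be a resolution of an irreducible component of the fiber of $\mathcal U\to Y$ over $y$. Pulling back $\mathcal U$ gives a $\CP^1$-bundle $Z\to B$ with a section $s$, and a morphism
\begin{equation}\label{eq:cone}
\nu\colon Z\to Y,\qquad \nu(s)=\{y\},\qquad\dim Z\geq e-1+c .
\end{equation}
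By (R2), $\nu$ is generically finite onto its image. We will use the following consequence of the Leray-Hirsch theorem.
\begin{enumerate}
\item[(LH)] On a $\CP^1$-bundle over a connected base, a class in $H^2(\,\cdot\,,\R)$ that vanishes on a given section is determined by its degree on a fiber.
\end{enumerate}

\begin{lemma}\label{lem:cover}
Every family of short curves covers $M$.
\end{lemma}

\begin{proof}
Suppose that $c\geq1$. Let $\mathcal H$ be the component of $\Hom(\CP^1,M)$ corresponding to $\mathcal V$, with its reduced structure, and let $f\in\mathcal H$ be general. Let $\mathcal F\subset f^*T$ be the subbundle that agrees generically with $f^*TY$, and put $\mathcal N_f=f^*T/\mathcal F$. Tangent vectors to $\mathcal H$ at $f$ are sections of $\mathcal F$. By generic smoothness they span its general fiber, so $H^1(\CP^1,\mathcal F)=0$. Hence
\[
e+n\leq\dim\mathcal H\leq h^0(\mathcal F)=e-\deg\mathcal N_f+n-c,
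\]
and $\deg\mathcal N_f<0$.

Carry out the construction \eqref{eq:cone} with a fiber component through a general point of $\mathcal U$. Then $y$ is a smooth point of $Y$, and $\deg\mathcal N_f<0$ for the general fiber $f$ of $Z\to B$. The tangent spaces of $Y$ define a rational section of a Grassmann bundle of $\nu^*T$. Its indeterminacy locus has codimension at least two and is disjoint from $s$. Resolve it by a birational morphism $\mu\colon\tilde Z\to Z$ from a projective manifold, which is an isomorphism away from this locus. Put $\tilde\nu=\nu\circ\mu$. We obtain a quotient bundle $\mathcal N$ of $\tilde\nu^*T$ that extends the pullback of the normal bundle of the smooth part of $Y$.

The class $\mu_*c_1(\mathcal N)$ vanishes on $s$, because $\nu$ is constant there. A general fiber of $Z\to B$ misses the indeterminacy locus, so the class has negative degree on it. By (LH) it equals $-a\,\nu^*[\omega]$ for some $a>0$. With $m=\dim Z$ we get
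\[
\int_{\tilde Z}c_1(\mathcal N)\wedge\tilde\nu^*\omega^{m-1}=-a\int_Z\nu^*\omega^m<0 .
\]
On the other hand, $\tilde\nu$ is an immersion into the smooth part of $Y$ on a dense open set. There the Chern form of the quotient metric satisfies
\[
2\pi m\,c_1(\mathcal N)\wedge\tilde\nu^*\omega^{m-1}\geq\Bis\bigl(d\tilde\nu(T\tilde Z),(TY)^\perp\bigr)\,\tilde\nu^*\omega^m\geq0
\]
by Lemma \ref{lem:curvature}(b), since $m\geq e>\frac n2$. This is a contradiction.
\end{proof}

Next we compare two families by means of chains through two fixed points. Such chains also play a central role in the characterization of quadrics in \cite{Miyaoka,DH}.

\begin{lemma}\label{lem:samedegree}
All short curves have the same degree.
\end{lemma}

\begin{proof}
If there is a short curve of degree $n+1$, then $M\cong\CP^n$ by Lemma \ref{lem:cover} and (R4), and the claim is clear. Otherwise let $d_1$ be the least degree of a rational curve, and suppose that there is one of degree $d_2$ with $d_1<d_2\leq n$. By Lemma \ref{lem:length},
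\[
n+3\leq d_1+d_2<3d_1 .
\]

\emph{The moduli space.} Consider the projective moduli space of stable maps of genus zero and degree $d_1+d_2$ with two marked points, with its evaluation map to $M\times M$; see \cite{FP}. Let $\mathcal M$ be the part lying over a dense Zariski open set $O\subset M\times M$ that is invariant under interchanging the factors. By (R1) and a dimension count we can choose $O$ so that, for $(x,y)\in O$, we have $x\neq y$, no rational curve of degree at most $n$ contains both points, and all curves of degree at most $d_1+d_2$ through either point are free.

A stable map over $(x,y)\in O$ has at most two noncontracted components. If there are two, both have degree at most $d_2$, so neither image contains both $x$ and $y$. A multiple cover would also have an image of degree at most $d_2$, and so does not occur. By stability there are then no contracted components. Thus the map is either irreducible and birational onto its image, or a chain $\ell'\cup\ell''$ of two short curves with $x\in\ell'$ and $y\in\ell''$, whose node maps to a point $z\neq x,y$.

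These maps have no automorphisms and are unobstructed. Hence $\mathcal M$ is smooth of dimension $d_1+d_2+n-1$. The chains form a smooth divisor $D$, whose normal bundle is the tensor product of the tangent lines of $\ell'$ and $\ell''$ at the node. After shrinking $O$, both $\mathcal M$ and $D$ are smooth and proper over $O$. The \emph{type} $(\deg\ell',\deg\ell'')$ is locally constant on $D$.

\emph{A fiber with chains of two types.} By Lemma \ref{lem:cover} and \eqref{eq:cone}, the curves of degree $d_1$ through $x$ and those of degree $d_2$ through $y$ sweep out subvarieties whose dimensions add up to at least $d_1+d_2-2>n$. These meet, because their classes are positive multiples of powers of $[\omega]$. So some connected component $\mathcal M'$ of $\mathcal M$ contains a chain of type $(d_1,d_2)$.

The component $\mathcal M'$ also contains an irreducible map $(f;p_1,p_2)$. The set of pairs $(p_1,p_2)$ with $(f(p_1),f(p_2))\in O$ is Zariski open in $\CP^1\times\CP^1$, hence connected, and it is symmetric. So $\mathcal M'$ is invariant under interchanging the markings, and it contains a chain of type $(d_2,d_1)$ as well.

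In the Stein factorization $\mathcal M'\to O'\to O$, the second map is finite \'etale and $O'$ is connected. Each component of $D\cap\mathcal M'$ is smooth and proper over $O'$, hence maps onto $O'$. A fiber $F$ of $\mathcal M'\to O'$ is therefore a connected projective manifold of dimension
\[
m=d_1+d_2-n-1\geq2
\]
on which the smooth divisor $D\cap F$ has two disjoint components $D_1$ and $D_2$.

\emph{The contradiction.} Over $D_i$ the curves $\ell'$ form a $\CP^1$-bundle with two disjoint sections $s_x$ and $s_z$, given by the marking and the node. The pullback of $c_1(M)$ and the class $[s_z]$ both vanish on $s_x$. By (LH) the first is $\deg\ell'$ times the second. Restrict this relation to $s_z$ and argue in the same way for $\ell''$. This gives
\[
c_1(N_{D_i/F})=\Bigl(\frac1{\deg\ell'}+\frac1{\deg\ell''}\Bigr)z^*c_1(M).
\]
The map $z\colon D_i\to M$ is finite by (R2), so $N_{D_i/F}$ is ample. For an ample class $h$ on $F$ we obtain
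\[
D_1^2\,h^{m-2}>0,\qquad D_2^2\,h^{m-2}>0,\qquad D_1D_2\,h^{m-2}=0 .
\]
This contradicts the Hodge index theorem.
\end{proof}

\subsection{Generating the Second Homology}
To pass from rational curves to line bundles we need the following fact, which does not involve curvature.

\begin{proposition}\label{prop:graft}
On a Fano manifold $M$, the classes of rational curves generate $H_2(M,\Z)$.
\end{proposition}

We claim no novelty for this statement. By Tian and Zong \cite{TZ} it amounts to the integral Hodge conjecture for one-cycles on $M$, which is the subject of the recent preprints \cite{HW,IHC}; see also \cite{DGX}. To keep the paper independent of these, we give a direct proof. The idea of correcting a smooth map by grafting many small spheres comes from Gournay \cite{Gournay}, who follows work of Taubes and Donaldson \cite{Donaldson} on instantons.

\begin{proof}
By (R3) and the Hurewicz theorem, every class is represented by a smooth map $f_0\colon\CP^1\to M$ that is constant near $\infty$. Changing the sign of the class if necessary, we assume $k=\deg f_0^*T\geq0$. Fix a Hermitian metric on $M$.

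\emph{Step 1: spheres with prescribed derivative.} Given $x\in M$, take a very free curve $u$ with $u(0)=x$. Replacing $u(\tau)$ by $u(\tau^2)$, we may assume $u'(0)=0$. Since $H^1(\CP^1,u^*T(-2))=0$, the map $\Hom(\CP^1,M)\to T$, $u\mapsto u'(0)$, is a submersion at $u$. It therefore has a holomorphic section near $0\in T_x$. Rescaling $\tau$ enlarges the domain of this section in the fiber direction. So there is a finite cover of $M$ by open sets $O_i\Subset O_i'$ with the following property. For every $c_0>0$ there are holomorphic maps
\[
\Gamma_i\colon\CP^1\times\{v\in T|_{O_i'}:|v|<2c_0\}\to M
\]
such that $\Gamma_i(0,v)$ is the base point of $v$ and $\partial_\tau\Gamma_i(0,v)=v$.

\emph{Step 2: charts along $f_0$.} Take finitely many holomorphic charts $\psi_a$ and a subordinate partition of unity $\lambda_a$. For $y$ near $x$, the vector
\[
\sum_a\lambda_a(x)\,(d\psi_a)_x^{-1}\bigl(\psi_a(y)-\psi_a(x)\bigr)\in T_x
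\]
is holomorphic in $y$, with derivative the identity at $y=x$. Its inverse $\operatorname{ex}_x$ is a holomorphic chart on a ball of uniform radius in $T_x$, and it depends smoothly on $x$.

Choose a smooth frame $\xi_1,\dots,\xi_n$ of $f_0^*T$ over $\CC$ such that $z^k\xi_1,\xi_2,\dots,\xi_n$ are constant for large $|z|$. For small $w\in\CC^n$ set
\[
\Phi(z,w)=\Phi_z(w)=\operatorname{ex}_{f_0(z)}\Bigl(\sum_aw_a\xi_a(z)\Bigr).
\]
Since $k\geq0$, this map extends to $z=\infty$. It is holomorphic in $w$, and jointly holomorphic for $z$ outside a compact subset of the interior of some closed square $\Sigma\subset\CC$. Let $\BB_r\subset\CC^n$ be the closed ball of radius $r$. Fix $\rho>0$ so small that $\Phi$ is defined near $\CP^1\times\BB_{4\rho}$ and that each $\Phi_z$, $z\in\Sigma$, maps a neighborhood of $\BB_{4\rho}$ biholomorphically into some $O_i$. Define $b(z,w)\in\CC^n$ by
\begin{equation}\label{eq:b}
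\partial_{\bar z}\Phi+D_w\Phi\cdot b=0,
\end{equation}
where derivatives are taken in holomorphic coordinates on $M$. Then $b$ is smooth, holomorphic in $w$, and zero for $z\notin\Sigma$. Choose $c_0>\sup|\partial_{\bar z}\Phi|$ in Step 1.

\emph{Step 3: grafting.} Divide $\Sigma$ into squares $\Sigma_j$ with centers $z_j$ and small side $\delta$. All constants below are independent of $\delta$ and $j$. Define a holomorphic vector field $v_j$ on $\Phi_{z_j}(\BB_{4\rho})\subset O_{i(j)}$ by $v_j(\Phi(z_j,w))=\partial_{\bar z}\Phi(z_j,w)$. For $(z,w)\in\Sigma_j\times\BB_{3\rho}$ set
\[
\tau_j(z)=\frac{\delta^2}{\pi(z-z_j)}\in\CP^1,\qquad
\Psi_j(z,w)=\Gamma_{i(j)}\bigl(\tau_j(z),v_j(\Phi(z,w))\bigr).
\]
Since $\Psi_j$ is a holomorphic function of $z$ and $\Phi(z,w)$, it satisfies \eqref{eq:b} with the same $b$.

On the annulus $A_j=\{\delta/4\leq|z-z_j|\leq\delta/2\}$ we have $\tau_j=O(\delta)$. Expanding in $\tau$, we find that there $\Psi_j(z,w)=\Phi(z,w+h_j(z,w))$, where $h_j$ is holomorphic in $w$ and
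\[
h_j(z,w)=-\tau_j(z)\,b(z_j,w)+O(\delta^2).
\]
From now on let $w\in\BB_{2\rho}$. Cauchy's estimates give $D_wh_j=O(\delta)$. Equation \eqref{eq:b} for $\Psi_j$ says that
\begin{equation}\label{eq:h}
\partial_{\bar z}h_j+(\id+D_wh_j)\,b(z,w)=b(z,w+h_j),
\end{equation}
so also $\partial_{\bar z}h_j=O(\delta)$.

Let $\chi_j$ be a cutoff function that equals $1$ near $\{|z-z_j|\leq\delta/4\}$, is supported in $\{|z-z_j|<\delta/2\}$, and has $|d\chi_j|=O(\delta^{-1})$. Define a smooth map $\Phi^\delta\colon\CP^1\times\BB_{2\rho}\to M$ by
\[
\Phi^\delta(z,w)=
\begin{cases}
\Psi_j(z,w),&|z-z_j|\leq\delta/4,\\
\Phi(z,w+\chi_jh_j),&z\in A_j,\\
\Phi(z,w),&\text{otherwise.}
\end{cases}
\]
Put $b^\delta=b$ outside the annuli, and on $A_j$ put
\[
b^\delta=(\id+\chi_jD_wh_j)^{-1}\bigl(b(z,w+\chi_jh_j)-\partial_{\bar z}(\chi_jh_j)\bigr).
\]
By \eqref{eq:h} these definitions fit together smoothly. The function $b^\delta$ is holomorphic in $w$, and
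\begin{equation}\label{eq:bdelta}
\partial_{\bar z}\Phi^\delta+D_w\Phi^\delta\cdot b^\delta=0 .
\end{equation}
The estimates above give
\[
b^\delta(z,w)=\bigl(1+\tau_j\,\partial_{\bar z}\chi_j\bigr)\,b(z_j,w)+O(\delta)\qquad\text{for }z\in\Sigma_j .
\]
By the Cauchy-Pompeiu formula, $\int_{\Sigma_j}\tau_j\,\partial_{\bar z}\chi_j\,dA=-\delta^2$. Hence
\begin{equation}\label{eq:mean}
|b^\delta|\leq c_1,\qquad\int_{\Sigma_j}b^\delta(z,w)\,dA(z)=O(\delta^3).
\end{equation}
By Cauchy's estimates, $b^\delta$ is also uniformly Lipschitz in $w\in\BB_\rho$.

\emph{Step 4: solving the equation.} For continuous $w\colon\Sigma\to\BB_\rho$ let
\[
(\mathcal Tw)(z)=\frac1\pi\int_\Sigma\frac{b^\delta(\zeta,w(\zeta))}{z-\zeta}\,dA(\zeta).
\]
As $|b^\delta|\leq c_1$, the $C^{1/2}$-seminorm of $\mathcal Tw$ is bounded by a constant $c_2$ independent of $\delta$ and $w$. Let $\mathcal W$ be the set of maps $\Sigma\to\BB_\rho$ with $C^{1/2}$-seminorm at most $c_2$. It is convex and compact in the uniform topology, and $\mathcal T$ is continuous on it.

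For $w\in\mathcal W$, \eqref{eq:mean} gives $\int_{\Sigma_j}b^\delta(\zeta,w(\zeta))\,dA=O(\delta^{5/2})$. The squares with $|z-z_j|\leq2\delta$ contribute $O(\delta)$ to $(\mathcal Tw)(z)$. Each other square contributes
\[
O\Bigl(\frac{\delta^{5/2}}{|z-z_j|}+\frac{\delta^3}{|z-z_j|^2}\Bigr).
\]
Summing over $j$, we get $\sup_{\CC}|\mathcal Tw|=O(\delta^{1/2})$. For small $\delta$, therefore, $\mathcal T$ maps $\mathcal W$ into itself, and it has a fixed point by Schauder's theorem. The integral extends this fixed point to a $C^1$ map $w\colon\CP^1\to\BB_\rho$ with $w(\infty)=0$ and $\partial_{\bar z}w=b^\delta(z,w)$. By \eqref{eq:bdelta}, the map $f(z)=\Phi^\delta(z,w(z))$ is holomorphic.

\emph{Step 5: the class of $f$.} The map $f$ is homotopic to $\Phi^\delta(\cdot,0)$, which equals $f_0$ outside the discs $\{|z-z_j|\leq\delta/2\}$. Let $u_j=\Gamma_{i(j)}(\cdot,v_j(f_0(z_j)))$. On the $j$-th disc, $\Phi^\delta(\cdot,0)$ is $O(\delta)$-close to $u_j\circ\tau_j$. Both the restriction of $f_0$ to this disc and the remaining part $\{|\tau|\leq2\delta/\pi\}$ of $u_j$ are $O(\delta)$-close to the point $f_0(z_j)$. For small $\delta$ it follows that $[f]=[f_0]+\sum_j[u_j]$. The maps $f$ and $u_j$ are holomorphic, which proves the proposition.
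\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Let $d\geq\frac n2+1$ be the common degree of the short curves. By (R2), $d$ divides the degree of every rational curve. By Proposition \ref{prop:graft}, it divides $c_1(M)$ in $\Hom(H_2(M,\Z),\Z)$. Since $M$ is Fano, this group equals $H^2(M,\Z)=\operatorname{Pic}(M)$.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proof}

We use the following case of the theorems of Druel and Paris \cite[Theorems A and B]{DP}.
\begin{enumerate}
\item[(DP)] Let $\mathcal O(1)$ be an ample line bundle on a projective manifold $M^n$. If $H^0(M,T^{\otimes k}(-m))\neq0$ for some integers $m\geq k\geq1$, then $M$ is isomorphic to $\CP^n$ or $Q^n$.
\end{enumerate}

\begin{proposition}\label{prop:koszul}
Let $M$ be a Fano manifold of dimension $n\geq3$ such that
\begin{enumerate}
\item[(i)] $\chi(M,\Omega^p)=(-1)^p$ for $0\leq p\leq n$,
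\item[(ii)] $H^q(M,\Omega^p\otimes L)=0$ for all ample $L$, $p\geq0$ and $q\geq1$,
\item[(iii)] $-K_M=dH$ for a divisor $H$ and an integer $d>\frac{n+1}2$.
\end{enumerate}
Then $M\cong\CP^n$.
\end{proposition}

\begin{proof}
The quadric violates (ii), since on $Q^n$ the bundle $\Omega^{n-1}(n-2)\cong T(-2)\cong\Omega^1$ has nonzero $H^1$. Suppose that $M\not\cong\CP^n$, and write $\mathcal O(1)=\mathcal O(H)$. Then (DP) gives
\begin{equation}\label{eq:DP}
H^0\bigl(M,\textstyle\bigwedge^kT(-m)\bigr)=0\qquad\text{for }m\geq k\geq1 .
\end{equation}
Since $\bigwedge^nT(-d)$ is trivial, $s=n-d$ is positive.

Let $E=T(-1)$. We have $\sum_p(-1)^p\operatorname{ch}(\bigwedge^pE^*)=c_n(E)\operatorname{td}(E)^{-1}=c_n(E)$. So the Hirzebruch-Riemann-Roch theorem gives, for every integer $j$,
\[
\int_Mc_n(E)=\sum_{p=0}^n(-1)^p\chi\bigl(M,\Omega^p(p-j)\bigr).
\]
For $0\leq j\leq n$ set
\[
a(j)=\sum_{p>j}(-1)^ph^0\bigl(M,\Omega^p(p-j)\bigr).
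\]
In the sum for $\int_Mc_n(E)$, the term $p=j$ equals $1$ by (i). The terms $p>j$ add up to $a(j)$ by (ii). For $p<j$, Serre duality gives
\[
(-1)^p\chi\bigl(\Omega^p(p-j)\bigr)=(-1)^{n-p}\chi\bigl(\Omega^{n-p}((n-p)-(n-j))\bigr),
\]
so these terms add up to $a(n-j)$. Thus
\begin{equation}\label{eq:chern}
\int_Mc_n(E)=1+a(j)+a(n-j),\qquad0\leq j\leq n .
\end{equation}

Now $\Omega^p(p-j)\cong\bigwedge^{n-p}T\bigl(-(n-p)-(j-s)\bigr)$. If $j\geq s$ and $p<n$, this bundle has no sections by \eqref{eq:DP}. For $p=n$ it is $\mathcal O(s-j)$. Hence
\[
a(s)=(-1)^n,\qquad a(j)=0\quad\text{for }j>s .
\]
By (iii) we have $n-s-1=d-1>s$. So \eqref{eq:chern} gives $\int_Mc_n(E)=1+(-1)^n$ for $j=s$, and $\int_Mc_n(E)=1$ for $j=s+1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonnegative}]
If $U=\emptyset$, then $C\geq0$ and the bisectional curvature is nonnegative. By Mok's theorem \cite{Mok}, the universal cover is a K\"ahler product of a flat $\CC^k$, projective spaces with K\"ahler metrics, and irreducible compact Hermitian symmetric spaces of rank at least two. The Calabi operator of a factor of the last kind has a negative eigenvalue, see Table \ref{tab:symmetric}. So no such factor occurs, and (c) holds.

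If $U\neq\emptyset$ and (b) fails, then $(*)$ holds. Corollary \ref{cor:bott} and Theorem \ref{thm:index} provide the hypotheses of Proposition \ref{prop:koszul}, and (a) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Apply Theorem \ref{thm:nonnegative}. The symmetric quadric is not $\frac n2$-positive. On a nontrivial K\"ahler product, including $\CC^n$, the kernel of $C$ has dimension at least $n-1\geq\lceil\frac n2\rceil$, so $C$ is not $\frac n2$-positive either. In case (c) the universal cover must therefore be $\CP^n$. Every automorphism of $\CP^n$ has a fixed point, so $M\cong\CP^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tachibana}]
A K\"ahler metric of constant scalar curvature on a projective space has harmonic Ricci form, so it is Einstein. By \cite{BM} it is a Fubini-Study metric, up to scaling and automorphisms. This applies to $M$ in case (a) of Theorem \ref{thm:nonnegative}, and to each $g_i$ in case (c). Hence $g$ is locally symmetric. If $g$ is Einstein and not flat, there is no Euclidean factor, and $M$ is Fano and so simply connected. The last claim follows from Theorem \ref{thm:positive}.
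\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Hermitian symmetric spaces}
By \cite{CV,Borel}, the Calabi operator of an irreducible compact Hermitian symmetric space of rank at least two has exactly two eigenvalues. Scale the metric so that they are $2$ and $-\nu<0$, and let $\mu$ be the multiplicity of $-\nu$. Then $C$ is $k$-nonnegative exactly for $k\geq k_0=\mu(1+\frac\nu2)$. Table \ref{tab:symmetric} lists the values.

\begin{table}[!ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|c|}
\hline
Space & $n$ & $\nu$ & $\mu$ & $2k_0/n$\\
\hline\hline
$Q^n$, $n\geq3$ & $n$ & $n-2$ & $1$ & $1$\\
\hline
$\mathrm{Gr}(a,a+b)$, $a,b\geq2$ & $ab$ & $2$ & $\binom a2\binom b2$ & $(a-1)(b-1)$\\
\hline
$SO(2m)/U(m)$, $m\geq4$ & $\binom m2$ & $4$ & $\binom m4$ & $\binom{m-2}2$\\
\hline
$Sp(m)/U(m)$, $m\geq2$ & $\binom{m+1}2$ & $1$ & $\frac{m^2(m^2-1)}{12}$ & $\binom m2$\\
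\hline
$E_6/(Spin(10)\cdot U(1))$ & $16$ & $6$ & $10$ & $5$\\
\hline
$E_7/(E_6\cdot U(1))$ & $27$ & $8$ & $27$ & $10$\\
\hline
\end{tabular}
\medskip
\caption{The Calabi operator on symmetric spaces of higher rank}
\label{tab:symmetric}
\end{table}

The last column equals $1$ only for quadrics, in view of $\mathrm{Gr}(2,4)=Q^4$, $SO(8)/U(4)=Q^6$ and $Sp(2)/U(2)=Q^3$. In every row it equals $n+1$ minus the Fano index, which motivates the question in the introduction.

\subsection{Quadrics and products}
For $k>\frac n2$, the symmetric metric on $Q^n$ and all K\"ahler metrics $C^2$-close to it are $k$-positive. This includes $Q^2=\CP^1\times\CP^1$. So Theorems \ref{thm:positive} and \ref{thm:nonnegative} fail for every larger constant, in even and in odd dimensions. At $k=\frac n2$ and for $n\geq3$, Theorem \ref{thm:nonnegative} shows that the only $k$-nonnegative K\"ahler metrics on $Q^n$ are the symmetric ones.

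Finally, products of flat tori and projective spaces with metrics close to the Fubini-Study metric have $C\geq0$. So the metrics in cases (a) and (c) of Theorem \ref{thm:nonnegative} need not be symmetric.

\end{document}
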